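# Separable deformations realise Jacobi algebras of small growth as contraction algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brown and Wemyss conjectured that the Jacobi algebra of a noncommutative power series is the contraction algebra of a smooth threefold whenever it is finite-dimensional or of linear growth. They proved this in types A and D. We prove the conjecture in general. Following a method of Lauda and Pfeiffer, we replace a truncated polynomial algebra by a separable deformation. This turns the power series into a state sum on a quiver, where its growth can be estimated. The power series that escape the estimate reduce to standard forms, all of which come from threefolds. Thus every such Jacobi algebra is either a contraction algebra or of at least cubic growth. We also prove Wemyss's conjecture that a finite-dimensional contraction algebra deforms to only one semisimple algebra.

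## 1 Introduction

Let $X\to\operatorname{Spec}R$ be a crepant projective birational morphism from a smooth complex threefold to a complete local compound Du Val (cDV) singularity, with irreducible closed fibre of dimension one. Donovan and Wemyss [DW1, DW2] attach to it a local algebra, the *contraction algebra*, which controls the noncommutative deformations of the curve. This algebra is finite-dimensional precisely when the morphism is a flopping contraction. It is always the Jacobi algebra of a noncommutative power series [VdB].

This article determines which Jacobi algebras occur. The introduction explains the argument, and the proofs begin in Section 2.

### 1.1 Overview of the Realisation Conjecture

Let $\mathfrak m$ be the maximal ideal of $\mathbb C\langle\langle x_1,\dots,x_k\rangle\rangle$. A *potential* is an element $W\in\mathfrak m^2$, taken up to rotation of its words. To form the cyclic derivative $\partial_{x_i}W$, rotate each occurrence of $x_i$ to the front, delete it, and sum. We write $O_j$ for terms of degree at least $j$.

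**Definition 1.1** (see [BW]). The *Jacobi algebra* $\operatorname{Jac}(W)$ is the quotient by the closed ideal generated by the $\partial_{x_i}W$. Its *growth function* is
$$\gamma_W(n)=\dim\operatorname{Jac}(W)/\mathfrak m^n.$$
The potential is *geometric* if $\operatorname{Jac}(W)$ is isomorphic to the contraction algebra of some $X\to\operatorname{Spec}R$ as above.

The *Realisation Conjecture* of Brown and Wemyss [BW] asserts that $W$ is geometric whenever
$$\inf\{r:\gamma_W(n)=O(n^r)\}\le1.$$
They prove it except in type E, where $W$ reduces to a potential $x^3+O_4$ in two variables. They have announced further work on normal forms in that case, but we know of no published proof of the conjecture there. Karmazyn [Ka] constructed geometric examples of type E, and Davison [Da] proved a positivity property that the conjecture predicts.

There is a related problem about deformations. Deforming a flop deforms its contraction algebra to $\prod_jM_j(\mathbb C)^{n_j}$, where the $n_j$ are the Gopakumar–Vafa invariants [To, HT]. Wemyss conjectured that no other semisimple algebra can be reached. Jelisiejew and Smoktunowicz [JS] treat types A and D, and [SS] studies the type E potentials $x^3+xy^3+p(y)$.

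We therefore address two questions:

1. Is every potential of at most linear growth geometric?
2. Does a finite-dimensional Jacobi algebra determine its semisimple deformation?

### 1.2 Separable deformations

In their extension of Khovanov homology to tangles, Lauda and Pfeiffer [LP] meet the algebra $k[y]/(y^2)$, over which their gluing construction fails. Building on Lee's deformation [Le], they regard it as the associated graded algebra of a filtered strongly separable one. They compute there by a state sum and return through the filtration.

We use the same three steps, although no theorem of [LP] is needed. The term $x^3$ has Jacobi algebra $\mathbb C[x]/(x^2)$. Replacing it by $x^3-3\varepsilon^2x$ gives a separable algebra with two primitive idempotents. Colouring the gaps of each word by these idempotents turns $W$ into a potential on a quiver with two vertices.

Suppose, for example, that all other terms of $W$ contain at least four letters $y$. Then the new potential is essentially quartic, and a Golod–Shafarevich argument gives cubic growth. This lower bound survives at $\varepsilon=0$. Versions with two, three and four colours exclude the three families of type E that a direct weighted count does not reach.

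### 1.3 Standard potentials

We use the following five types. Each comes with a Dynkin diagram $\Delta$ and a vertex $v$.

| type | $(a,b,c)$ | $\Delta$ | $v$ |
|---|---|---|---|
| $D_4$ | $(2,2,2)$ | $D_4$ | centre |
| $E_6$ | $(2,3,3)$ | $E_6$ | centre |
| $E_7$ | $(2,3,4)$ | $E_7$ | centre |
| $E_8$ | $(2,3,5)$ | $E_8$ | centre |
| $E_8'$ | $(-,4,5)$ | $E_8$ | neighbour of the centre on the long leg |

In the first four types, put $z=x+y$, give $x$ and $y$ weight $1$, and let $\operatorname{tr}$ be the identity. In type $E_8'$, put
$$z=\begin{pmatrix}y&x\\1&0\end{pmatrix},$$
give $x$ weight $2$ and $y$ weight $1$, and let $\operatorname{tr}$ be the matrix trace. In all cases $\operatorname{tr}z^m$ is homogeneous of weight $m$.

**Definition 1.2.** A *standard potential* is
$$W=F(x)+G(y)-\operatorname{tr}H(z),$$
where $F,G,H$ are power series in one variable of orders exactly $a+1$, $b+1$, $c+1$. In type $E_8'$ we take $F=0$.

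Potentials of the first four shapes appear in work of Cachazo, Katz and Vafa [CKV] and of Karmazyn [Ka]. The trace in the fifth is a noncommutative version of Gepner's potential [Ge]. Our task is to show that nothing else is needed.

### 1.4 Summary

Both questions have affirmative answers.

1. Every Jacobi algebra either grows at least cubically, or is the Jacobi algebra of a one-variable or standard potential. In the latter case it is a contraction algebra (Theorem 4.5).
2. Any two semisimple deformations of a finite-dimensional Jacobi algebra have the same matrix sizes, with multiplicities (Theorem 5.1).

## 2 Preliminaries

In this section, we collect the tools for changing variables, estimating growth and constructing threefolds.

### 2.1 Potentials

Automorphisms of the power series algebra, and rescalings of $W$, preserve $\operatorname{Jac}(W)$ up to isomorphism. We also use potentials on quivers. These are formal combinations of closed paths of positive length, up to rotation. Paths are read from left to right, so an arrow satisfies $\alpha=e_{s\alpha}\,\alpha\,e_{t\alpha}$. Every potential satisfies
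$$\sum_\alpha[\alpha,\partial_\alpha W]=0.\tag{2.1}$$

**Lemma 2.1** (compare [DWZ, BW]). Let $W(\mathbf v,\mathbf w)$ be a potential whose quadratic part is nondegenerate in the variables $\mathbf v$. Then the equations $\partial_{\mathbf v}W=0$ have a unique solution $\mathbf v=\phi(\mathbf w)$ without constant term, and substitution induces
$$\operatorname{Jac}(W)\cong\operatorname{Jac}\big(W(\phi(\mathbf w),\mathbf w)\big).$$

*Proof.* The $\partial_{\mathbf v}W$ and the $\mathbf w$ form a coordinate system. So the quotient by the former is $\mathbb C\langle\langle\mathbf w\rangle\rangle$, which defines $\phi$. By the chain rule, the cyclic derivatives of $W(\phi(\mathbf w),\mathbf w)$ are the images of the $\partial_{\mathbf w}W$. ∎

We call this *eliminating* $\mathbf v$.

### 2.2 Weights and filtrations

Give the arrows of a finite quiver $Q$ integer weights $0<|\alpha|<d$. Let $W$ be a potential on $Q$ whose terms all have weight at least $d$. Let $A_n=A_n(W)$ be the quotient of the path algebra by the $\partial_\alpha W$ and all paths of weight at least $n$. Thus $A_n=0$ for $n\le0$. Let $A_n^+$ be the ideal generated by the arrows.

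Write $\partial_\alpha W=\sum_\beta\beta W_{\beta\alpha}$, and consider
$$A_{n-d}\to\bigoplus_\alpha e_{s\alpha}A_{n-d+|\alpha|}\to\bigoplus_\beta e_{t\beta}A_{n-|\beta|}\to A_n^+\to0,\tag{2.2}$$
with maps
$$h\mapsto(\alpha h)_\alpha,\qquad(g_\alpha)\mapsto\Big(\sum_\alpha W_{\beta\alpha}g_\alpha\Big)_\beta,\qquad(f_\beta)\mapsto\sum_\beta\beta f_\beta.$$
By (2.1) we have $\sum_\alpha W_{\beta\alpha}\alpha=\partial_\beta W$, so this is a complex.

It is exact at the third and fourth terms. Indeed, each path of positive length has a unique first arrow, and the ideal $J$ of relations satisfies $J=\sum_\beta\beta J+\sum_\alpha(\partial_\alpha W)\,\mathbb CQ$. These statements hold over any commutative coefficient ring.

**Definition 2.2.** A potential $W_*$, homogeneous of weight $d$, is a *model* if (2.2) is also exact at the second term for all $n$, and $\dim A_n(W_*)\ge\kappa n^3$ for some $\kappa>0$.

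**Example 2.3.** The following are models on quivers with one vertex.

- (M1) $x[y,w]$, with weights $1,1,1$ and $d=3$.
- (M2) $[x,y]^2$, with weights $1,1$ and $d=4$.
- (M3) $[x,y]^2+x^3$, with $|x|=2$, $|y|=1$ and $d=6$.

Their graded Jacobi algebras are a polynomial ring, the enveloping algebra of the Heisenberg Lie algebra, and an Ore extension of the commutative ring $\mathbb C[x,[x,y]]$ by $y$. Each is a domain, so the first map of (2.2) is injective. They have bases of ordered monomials in three elements, of weights $(1,1,1)$, $(1,1,2)$ and $(1,2,3)$ respectively. Each Hilbert series is therefore the inverse of
$$1-\sum_\alpha q^{|\alpha|}+\sum_\alpha q^{d-|\alpha|}-q^d.$$
Counting dimensions in each weight gives exactness at the second term.

We may multiply all weights by a positive integer. Two further operations produce models.

- *Coverings.* Grade the variables by $\mathbb Z/r$ so that $W_*$ has degree zero, and lift $W_*$ to the covering quiver with vertex set $\mathbb Z/r$. Then (2.2) is replaced by a sum of $r$ copies of itself.
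- *Heavy arrows.* Add a loop $\alpha$ with the term $\alpha^2$, or opposite arrows $\alpha,\beta$ with the term $\alpha\beta$, giving the new arrows weight $d/2$. The algebra is unchanged, and the middle map of (2.2) gains an isomorphism as a direct summand.

The next result is a weighted quiver form of the improved Golod–Shafarevich estimates of Iyudu, Smoktunowicz and Shkarin [IS, ISh].

**Proposition 2.4.** Suppose that the weighted quiver $Q$ has a model $W_*$ of weight $d$. If all terms of $W$ have weight at least $d$, then $\dim A_n(W)\ge\dim A_n(W_*)$ for all $n$.

*Proof.* Put $W_s=W_*+s(W-W_*)$. We show by induction on $n$ that $A_n(W_s)$ is free over $\mathbb C[s]_{(s)}$.

By induction, the first three terms of (2.2) are free. At $s=0$, the ranks of the first two maps add up to the rank of the second term. Generically these two ranks are no smaller, and their sum is no larger because (2.2) is a complex. So both ranks are constant, and the cokernel $A_n^+$ is free. Hence so is $A_n$.

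The generic dimension of $A_n(W_s)$ is thus $\dim A_n(W_*)$. Upper semicontinuity at $s=1$ proves the claim. ∎

### 2.3 Preprojective algebras

Let $S$ be a commutative $\mathbb C$-algebra and $\lambda\in S^\Delta$. The deformed preprojective algebra $\Pi^\lambda$ [CH] is the path algebra over $S$ of the doubled Dynkin quiver, modulo $\sum[\alpha,\alpha^*]=\sum\lambda_ie_i$. It is a finite $S$-module. We need two known facts.

**Proposition 2.5** (see [MOV, EOR] for (1), and [MOV, EE] for (2)).

1. Suppose that a chain with parameters $\lambda_1,\dots,\lambda_{m-1}$ is attached to the rest of $\Delta$ only by an edge from its first vertex to a vertex $o$. Let $\ell$ be the contribution of this edge to the relation at $o$. Closed paths at $o$ that visit only $o$ and the chain are polynomials in $\ell$. Cutting $\Pi^\lambda$ down to the vertices outside the chain replaces the chain, in the presentation, by the loop $\ell$ with the relation
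$$\ell(\ell+\lambda_1)\cdots(\ell+\lambda_1+\dots+\lambda_{m-1})=0.$$
2. For $S=\mathbb C$ and $\lambda=0$, every closed path of positive length is a sum of commutators.

Fix one of the five types. For monic polynomials $P_F,P_G,P_H$ over $S$ of degrees $a,b,c$, put
$$\mathcal C=S\langle x,y\rangle/\big(P_F(x),P_G(y),P_H(z)\big).\tag{2.3}$$
In type $E_8'$, omit $P_F$ and impose all four entries of $P_H(z)$.

**Proposition 2.6.** If the polynomials split over $S$, then $\mathcal C\cong e_v\Pi^\lambda e_v$, with $\lambda$ linear in the roots. On each component of $\Delta\setminus v$, the $\lambda_i$ are, up to a common sign, the successive differences of the roots of one polynomial. Transposing two successive roots acts on $\lambda$ by the corresponding simple reflection.

*Proof.* Call the roots $\xi_i,\eta_i,\zeta_i$.

In the first four types, assign $\xi_i-\xi_{i+1}$, $\eta_i-\eta_{i+1}$ and $\zeta_{i+1}-\zeta_i$ to the three legs. Assign $\zeta_1-\xi_1-\eta_1$ to the centre. Proposition 2.5(1) gives (2.3), with $x=\ell_1+\xi_1$, $y=\ell_2+\eta_1$ and $z=\zeta_1-\ell_3$.

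In type $E_8'$ we have $\Delta\setminus v=A_4\sqcup A_3$. Assign $\zeta_{i+1}-\zeta_i$ to $A_4$, starting at the short leg. Assign $\eta_i-\eta_{i+1}$ to $A_3$, starting next to $v$, and $\zeta_1+\zeta_2-\eta_1$ to $v$. In all five types, the assertion about reflections is immediate from these formulas.

It remains to identify the algebra in type $E_8'$. Factor $P_H=P_2P_3$, where
$$P_2(w)=(w-\zeta_1)(w-\zeta_2)=w^2-\mu w-\nu.$$
Cut $\Pi^\lambda$ down to $v$ and the centre. The result is generated by the arrows $\mathbf a,\mathbf b$ between these vertices and the loop $u=\ell_1+\zeta_2$ at the centre, with relations
$$P_2(u)=0,\qquad P_3(u+\mathbf{ab})=0,\qquad P_G(\mathbf{ba}+\mu)=0.$$
If only the first relation is imposed, the corner at $v$ is free on $\mathbf{ba}$ and $\mathbf bu\mathbf a$. We identify it with $S\langle x,y\rangle$ by
$$u=\begin{pmatrix}\mu&\nu\\1&0\end{pmatrix},\qquad\mathbf a=\begin{pmatrix}1\\0\end{pmatrix},\qquad\mathbf b=(y-\mu,\;x-\nu).\tag{2.4}$$
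Then $u+\mathbf{ab}=z$. The remaining relations in the corner are $P_G(y)$ and $\mathbf bu^iP_3(z)u^j\mathbf a$ for $i,j\in\{0,1\}$.

The columns $\mathbf a,u\mathbf a$ form a basis of $S^2$, and
$$P_2(z)=(u\mathbf a)\,\mathbf b+\mathbf a\,\big(\mathbf bu+(\mathbf{ba}-\mu)\mathbf b\big).$$
So the last four relations generate the same ideal as the entries of $P_2(z)P_3(z)$. ∎

**Lemma 2.7.** In type $E_8'$, let $N$ be a matrix over a quotient of $\mathbb C\langle x,y\rangle$ or of its completion. If $Nz=zN$ and $N_{21}=0$, then $N$ is a scalar matrix whose entry commutes with $x$ and $y$.

*Proof.* The second row of $Nz=zN$ gives $N_{22}=N_{11}$ and $N_{12}=0$. The first row gives the rest. ∎

### 2.4 Simultaneous partial resolutions

Put $\mathfrak h=\mathbb C^\Delta$. Let $\Sigma$ be the group generated by the simple reflections at the vertices other than $v$. The partial resolution of the Kleinian singularity that extracts only the curve $v$ has a standard deformation over $\mathfrak h/\Sigma$. Our geometric input is its description by Pinkham and by Katz and Morrison, together with Karmazyn's computation of its tilting algebra.

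**Theorem 2.8** (see [Pi, KM, Ka]). Let $\varphi\colon\operatorname{Spec}\mathbb C[[t]]\to\mathfrak h/\Sigma$ be an arc through the origin. Pull-back and completion give a crepant projective birational morphism $X_\varphi\to\operatorname{Spec}R_\varphi$ to a complete local cDV singularity, whose closed fibre is an irreducible curve. Its contraction algebra $\mathcal C_\varphi$ is finite over $\mathbb C[[t]]$. Moreover:

1. The singular points of the surface $t=0$ in $X_\varphi$ correspond to the components $A_{m-1}$ of $\Delta\setminus v$. At such a point $X_\varphi$ has the equation $w_1w_2=P(w)$. Here $P$ is monic of degree $m$, and the successive differences of its roots are the $\lambda_i$ of that component.
2. The formation of $\mathcal C_\varphi$ commutes with base change $t=s^N$.
3. If $\varphi$ lifts to an arc $\lambda$ in $\mathfrak h$, then $\mathcal C_\varphi\cong e_v\Pi^\lambda e_v$.

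The arcs we need lift only after base change, so we record a descent statement.

**Lemma 2.9.** Two finite $\mathbb C[[t]]$-algebras that become isomorphic over $\mathbb C[[s]]$, where $s^N=t$, are isomorphic.

*Proof.* They are the invariants of two semilinear actions of $\mathbb Z/N$ on one $\mathbb C[[s]]$-algebra $D$. Both actions are trivial on $D/sD$. So they differ by a cocycle with values in the group of $\mathbb C[[s]]$-algebra automorphisms congruent to the identity modulo $s$.

This group is complete for its congruence filtration. Taking logarithms shows that the successive quotients are complex vector spaces. The first cohomology of $\mathbb Z/N$ vanishes on each of them, so the two actions are conjugate. ∎

## 3 Potentials of cubic growth

In this section, we carry out the separable deformation of Section 1.2. We say that $W$ is *large* if $\gamma_W(n)\ge\kappa n^3$ for some $\kappa>0$.

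### 3.1 The state sum

**Definition 3.1.** Let $\Omega\subset\mathbb C^2$ be a finite set of points $p=(p_x,p_y)$. A *column* is the set of its points with a given $x$-coordinate. The quiver $Q_\Omega$ has vertex set $\Omega$ and the following arrows from $p$ to $q$:

- an arrow $x_{pq}$ if $p$ and $q$ lie in the same column, including $p=q$;
- an arrow $y_{pq}$ if $p=q$, or if $p$ and $q$ lie in different columns.

Define $\rho\colon\mathbb C\langle x,y\rangle\to\mathbb CQ_\Omega$ by
$$\rho(x)=\sum p_xe_p+\sum x_{pq},\qquad\rho(y)=\sum p_ye_p+\sum y_{pq}.$$
The *state sum* $U_\Omega$ of a polynomial $U$ is the part of $\rho(U)$ consisting of closed paths of positive length.

For $\varepsilon\ne0$ we identify $Q_{\varepsilon\Omega}$ with $Q_\Omega$.

**Proposition 3.2.** Let $|\Omega|=r$, and let $W_\varepsilon\in\mathbb C[\varepsilon]\langle x,y\rangle$ with $W_0\in\mathfrak m^2$. Suppose that $Q_\Omega$ carries weights and a model $W_*$ of weight $d$. Suppose also that, for every $\varepsilon\ne0$, all terms of $(W_\varepsilon)_{\varepsilon\Omega}$ have weight at least $d$. Then
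$$\gamma_{W_0}(rn)\ge\dim A_n(W_*).$$

*Proof.* Fix $\varepsilon\ne0$ and put $A=A_n((W_\varepsilon)_{\varepsilon\Omega})$. Regard its elements as matrices indexed by $\Omega$, with blocks given by the columns of $\Omega$. We consider $\rho\colon\mathbb C\langle x,y\rangle\to A$.

First, $\rho$ is surjective. The matrix $\rho(x)$ is block diagonal, and its blocks are distinct scalars plus nilpotents. So the block idempotents are polynomials in $\rho(x)$. The block diagonal part $D$ of $\rho(y)$ is diagonal, with distinct scalar parts within each block. Thus every $e_p$ lies in the image, and then so does every arrow.

Second, $\rho$ kills the cyclic derivatives. Put $X=\rho(\partial_xW_\varepsilon)$ and $Y=\rho(\partial_yW_\varepsilon)$. The relations of $A$ say that $X$ has zero diagonal blocks, and that $Y$ is block diagonal with zero diagonal entries. By (2.1),
$$[\rho(x),X]+[\rho(y),Y]=0.$$
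The diagonal blocks of this equation give $[D,Y]=0$. For distinct $p,q$ in one column, $\operatorname{ad}D$ acts on $e_pAe_q$ as a nonzero scalar plus a nilpotent operator. Hence $Y=0$. Likewise $\operatorname{ad}\rho(x)$ is invertible off the diagonal blocks, so $X=0$.

Finally, we let $\varepsilon$ tend to zero. For each word $w$ of length $r$, choose a polynomial $w'$ of degree less than $r$ with the same values on $\Omega$. Let $I\subset\mathbb C[\varepsilon]\langle x,y\rangle$ be the ideal generated by the elements
$$w-\varepsilon^rw'(x/\varepsilon,y/\varepsilon).$$
Modulo $I^n$, every word of length $rn$ is a combination of shorter words. Therefore
$$\mathbb C[\varepsilon]\langle x,y\rangle\big/\big(I^n+(\partial_xW_\varepsilon,\partial_yW_\varepsilon)\big)$$
is a finite $\mathbb C[\varepsilon]$-module. Its fibre at zero has dimension $\gamma_{W_0}(rn)$. Its fibre at $\varepsilon\ne0$ surjects onto $A$, since $\rho(I)\subset A^+$. Upper semicontinuity and Proposition 2.4 complete the proof. ∎

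### 3.2 Three degenerate families

**Theorem 3.3.** A potential $W$ in $x,y$ is large in each of the following cases.

1. $W=x^3+V$, where every word of $V$ contains at least four letters $y$.
2. $W=x^4+V$, where every word of $V$ contains at least three letters $y$.
3. $W=x^3+O_5$.

*Proof.* Each value of $\gamma_W$ depends on only finitely many terms of $W$, and the bounds below do not depend on $W$. We may therefore assume that $W$ is a polynomial, and apply Proposition 3.2.

(1) Take $\Omega=\{(\pm1,0)\}$ and $W_\varepsilon=W-3\varepsilon^2x$. Give the four $y$-arrows weight $1$ and the two $x$-loops weight $2$. The state sum of $x^3-3\varepsilon^2x$ has no linear term, and $\rho(y)$ has no scalar part. So all terms have weight at least $4$. A model is the double covering of (M2) with degrees $0,1$, together with two heavy loops.

(2) Take $\Omega=\{(0,0),(\pm1,0)\}$ and $W_\varepsilon=W-2\varepsilon^2x^2$. Give the nine $y$-arrows weight $2$ and the three $x$-loops weight $3$. For the same reasons, all terms have weight at least $6$. A model is the triple covering of (M1) with degrees $0,1,2$, together with three heavy loops.

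(3) Take $\Omega=\{\pm1\}^2$. The eight arrows between different columns form a doubled square. Give them weight $1$, and give all other arrows weight $2$. A model of weight $4$ is the fourfold covering of (M2) with degrees $1,-1$, together with heavy arrows.

There are twelve cycles of weight less than $4$: eight loops and four $2$-cycles between the columns. We describe their coefficients in $U_\Omega$. The loops record the partial derivatives of the abelianisation of $U$ at the four points. The $2$-cycle through $(1,i)$ and $(-1,j)$ records the coefficient of $\alpha\beta$ in
$$\operatorname{tr}U\left(\begin{pmatrix}1&0\\0&-1\end{pmatrix},\begin{pmatrix}i&\alpha\\\beta&j\end{pmatrix}\right).$$

These twelve coefficients can be prescribed by a polynomial of degree at most $4$, as the following three groups show.

- The polynomials $(x^2-1)g$, for $g=1,x,y,xy$, have independent $x$-derivatives on $\Omega$. Their other eight coefficients vanish.
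- The polynomials $y,y^2,xy,xy^2$ have independent $y$-derivatives on $\Omega$.
- The polynomials $y^3-3y$, $x(y^3-3y)$, $y^4-2y^2$ and $[x,y]^2$ have zero $y$-derivatives on $\Omega$. Their $2$-cycle coefficients are $3(i+j)$, $i-j$, $4(1+ij)$ and $-8$, which are independent functions on $\{\pm1\}^2$.

For each word $w$ of degree $m\ge5$ in $W$, choose $w'$ of degree at most $4$ with the same twelve coefficients. Define $W_\varepsilon$ by the replacements
$$x^3\mapsto x^3-3\varepsilon^2x,\qquad w\mapsto w-\varepsilon^mw'(x/\varepsilon,y/\varepsilon).$$
Then $W_0=W$. After rescaling the arrows, we see that each summand has all twelve coefficients zero on $\varepsilon\Omega$, as required. ∎

## 4 Realisation

In this section, we construct a threefold for each standard potential. We then show that every remaining potential in two variables reduces to a standard one.

### 4.1 Standard potentials are geometric

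**Proposition 4.1.** A standard potential $W$ is geometric, and $\gamma_W(n)=O(n)$.

*Proof.* Let $P_F,P_G,P_H\in\mathbb C[[t]][w]$ be the Weierstrass polynomials of $F'(w)-t$, $G'(w)-t$ and $H'(w)-t$, omitting the first in type $E_8'$. They are Eisenstein polynomials of degrees $a,b,c$. Let $\mathcal C$ be the algebra (2.3).

The polynomials split over some $\mathbb C[[s]]$ with $s^N=t$. Proposition 2.6 gives an arc $\lambda(s)$ in $\mathfrak h$. The Galois group permutes the roots, so this arc descends to an arc $\varphi$ in $\mathfrak h/\Sigma$ over $\mathbb C[[t]]$. By Theorem 2.8, the algebras $\mathcal C$ and $\mathcal C_\varphi$ become isomorphic over $\mathbb C[[s]]$. In particular $\mathcal C$ is finite over $\mathbb C[[t]]$, and Lemma 2.9 gives $\mathcal C\cong\mathcal C_\varphi$.

The threefold $X_\varphi$ is smooth at the smooth points of the surface $t=0$. At its other closed points it has the equation $w_1w_2=P(w)$ with $P$ Eisenstein, so it is smooth there too.

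The algebra $\mathcal C/t$ is finite-dimensional and connected graded. Hence $\mathcal C$ is complete local, and its relations can be rewritten as
$$F'(x)=t,\qquad G'(y)=t,\qquad H'(z)=t,$$
with $t$ central and the first relation omitted in type $E_8'$.

In the first four types, the Jacobi relations are $F'(x)=H'(z)=G'(y)$. Their common value commutes with $x$ and $y$. In type $E_8'$, they are $H'(z)_{21}=0$ and $H'(z)_{11}=G'(y)$, and Lemma 2.7 applies. In both cases, eliminating $t$ gives $\mathcal C\cong\operatorname{Jac}(W)$.

Since $t\in\mathfrak m$, we also have $\gamma_W(n)\le n\dim\mathcal C/t$. ∎

### 4.2 Traces

Let $E=\mathbb C\langle x,y\rangle/(x^a,y^b,z^c)$, with the conventions of (2.3).

**Lemma 4.2.** The space $E/[E,E]$ is spanned by the elements $x^i$, $y^i$ and $\operatorname{tr}z^i$ for $i\ge0$. In type $E_8'$, the powers of $x$ can be omitted.

*Proof.* Let $\tau$ be a trace on $E$ that vanishes on the listed elements. We show that $\tau=0$.

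In the first four types $E=e_v\Pi^0e_v$. Define a trace $\tau'$ on the doubled path algebra as follows. On a closed path through $v$, rotate it to start at $v$ and apply $\tau$. On all other paths put $\tau'=0$.

Consider the product of the preprojective relation at a vertex with a closed path at that vertex. If the path meets $v$, we can rotate the product to an element that vanishes in $e_v\Pi^0e_v$. Otherwise, each term of the product either avoids $v$ or rotates to a polynomial in a single one of $x,y,z$. In both cases $\tau'$ vanishes on it. Thus $\tau'$ descends to $\Pi^0$. Proposition 2.5(2) and $\tau(1)=0$ give $\tau=0$.

In type $E_8'$, use (2.4) with $\mu=\nu=0$, and put $w=\mathbf{ab}$, so that $z=u+w$. By the proof of Proposition 2.6, these matrices over $E$ satisfy
$$u^2=0,\qquad w^5=\mathbf ay^4\mathbf b=0,\qquad wz^3=wuz^3=0.$$
Consider the trace $\sigma=\tau\circ\operatorname{tr}$ on the free algebra in $u,w$. It vanishes on all powers of $u$, $w$ and $u+w$.

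It also vanishes on $g(u+w)^3$ for every word $g$. If $g$ contains $w$ or $u^2$, this follows from the displayed relations. For $g=1$ it holds by assumption. For $g=u$, use $\operatorname{tr}(uz^3)=\operatorname{tr}z^4$.

So $\sigma$ descends to $\mathbb C\langle u,w\rangle/(u^2,(u+w)^3,w^5)$, and the case $E_8$ gives $\sigma=0$. Since $\mathbf{ba}=y$ and $\mathbf bu\mathbf a=x$, every nonempty word in $x,y$ is, up to rotation, the trace of a word in $wu$ and $w$. Hence $\tau=0$. ∎

### 4.3 Reduction to standard form

**Definition 4.3.** A potential is *prepared* if
$$W=F(x)+G(y)-V(x,y),$$
where $F,G$ are as in Definition 1.2, and the lowest-weight part of $V$ is a nonzero multiple of $\operatorname{tr}z^{c+1}$.

**Proposition 4.4.** The Jacobi algebra of a prepared potential is isomorphic to that of a standard potential of the same type.

*Proof.* Rescale $W$ so that $V$ begins with $V_0=\operatorname{tr}z^{c+1}/(c+1)$. Put $T=\partial_yV_0$. In the first four types $T=z^c=\partial_xV_0$. In type $E_8'$ we have $T=(z^5)_{11}$.

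Let $r_x,r_y$ be the lowest-weight parts of $\partial_xW,\partial_yW$. Then $r_y$ is a nonzero multiple of $y^b$, with $T$ subtracted if $b=c$. The same description, with $x^a$, holds for $r_x$ in the first four types. In type $E_8'$ we have $r_x=-(z^5)_{21}$.

Consider the graded algebra
$$B=\mathbb C\langle x,y\rangle/(r_x,r_y,[y,T]).$$
In $B$, the element $T$ is central and $z^c=T$; in type $E_8'$ this is Lemma 2.7. Moreover $B/(T)=E$. By Lemma 4.2 and induction on the weight, $B/[B,B]$ is spanned by the elements $T^ix^j$, $T^iy^j$ and $\operatorname{tr}z^m$.

Consequently, every homogeneous potential of weight $m$ is a combination of $\operatorname{tr}z^m$ and of terms of weight $m$ of the forms
$$\xi r_x,\qquad\eta r_y,\qquad\theta[y,T],\qquad T^iy^j,\qquad T^ix^j.\tag{4.1}$$
The last form is not needed in type $E_8'$.

Fix $m>c+1$. We show that any multiple of a term in (4.1) can be added to $V$, up to terms of higher weight, without changing the Jacobi algebra. The series $F,G$ may change, but their leading terms will not.

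*Substitutions.* The automorphism $x\mapsto x+\xi$ changes $W$ by $\xi r_x$ and terms of higher weight, because $\xi$ has greater weight than $x$. Likewise $y\mapsto y+\eta$ produces $\eta r_y$. We absorb these changes into $V$. The automorphism $y\mapsto(1+\theta)y(1+\theta)^{-1}$ fixes $F(x)+G(y)$ up to rotation. It changes $V$ by $\theta[y,T]$ and terms of higher weight.

*Pure powers.* A multiple of $y^m$ can be moved between $V$ and $G$, and a multiple of $x^m$ between $V$ and $F$.

*The terms $T^iy^j$ with $i\ge1$.* Here we adapt the classical generating function of a canonical transformation. Put $K(u,y)=\kappa u^iy^j$, where $ci+j=m$ and $\kappa\in\mathbb C$. Note that $j\ge2$ if $i=1$. Using ordinary partial derivatives, define power series in one variable by
$$u(y)+K_y(u(y),y)=G'(y),\qquad Y(y)=y+K_u(u(y),y),\qquad\widetilde G'(Y(y))=u(y),$$
with $u(0)=\widetilde G(0)=0$. The first equation gives $u(y)=G'(y)(1+O(y))$, and the second gives $Y(y)=y+O(y^2)$. So $\widetilde G$ is well defined and has the same leading term as $G$.

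Now consider the potential in four noncommuting variables
$$\widehat W(x,y,u,Y)=F(x)+\widetilde G(Y)+u(y-Y)+K(u,y)-V(x,y).$$
Its quadratic part is nondegenerate in $(u,Y)$, and also in $(u,y)$.

Eliminate $(u,Y)$ first. The series $u(y),Y(y)$ solve the required equations. After substitution, $\widetilde G(Y)+u(y-Y)+K(u,y)$ is a series in $y$ with derivative $u+K_y=G'(y)$. Thus
$$\operatorname{Jac}(\widehat W)\cong\operatorname{Jac}(W).$$

Now eliminate $(u,y)$ instead. The equations are
$$y=Y-\partial_uK,\qquad u=\partial_yV-\partial_yK.$$
Give $Y$ weight $1$ and solve by iteration. We find $y=Y+\delta$, where $\delta$ has weight at least $m-c\ge2$, and $u=T(x,Y)$ up to terms of higher weight. Modulo rotations and terms of weight greater than $m$,
$$V(x,Y+\delta)=V(x,Y)+T\delta,\qquad u\delta=T\delta,\qquad K(u,y)=\kappa T^iY^j.$$
The resulting potential is therefore $F(x)+\widetilde G(Y)-\widetilde V(x,Y)$, where
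$$\widetilde V=V-\kappa T^iY^j+\text{terms of weight greater than }m.$$
Renaming $Y$ as $y$ gives the desired change. The isomorphism of Jacobi algebras is induced by the automorphism $y\mapsto y+\delta$. In the first four types, $T^ix^j$ is treated in the same way.

*Convergence.* Apply these operations for $m=c+2,c+3,\dots$, making the weight $m$ part of $V$ a multiple of $\operatorname{tr}z^m$. Only finitely many operations are needed for each $m$, and $r_x,r_y,T$ never change. The automorphisms used at stage $m$ tend to the identity as $m\to\infty$. The changes in $F,G$ tend to zero, since $i+j\ge m/c$.

The potentials therefore converge to a standard potential, and the composite automorphisms converge to an automorphism. The latter identifies the two Jacobi ideals modulo every power of $\mathfrak m$. As the ideals are closed, it identifies them. ∎

### 4.4 Main results

**Theorem 4.5.** For every potential $W\in\mathbb C\langle\langle x_1,\dots,x_k\rangle\rangle$, exactly one of the following holds.

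1. $\operatorname{Jac}(W)$ is isomorphic to the Jacobi algebra of a one-variable or standard potential. In this case $W$ is geometric and $\gamma_W(n)=O(n)$.
2. $\gamma_W(n)\ge\kappa n^3$ for some $\kappa>0$.

In particular, the Realisation Conjecture is true.

*Proof.* By Lemma 2.1 we may assume that $W\in\mathfrak m^3$.

If $k\le1$, the Jacobi algebra is $\mathbb C[[t]]/(t^j)$ for some $j\ge1$, or $\mathbb C[[t]]$. These are the contraction algebras of the crepant resolutions of $w_1w_2=w(w+t^j)$ and $w_1w_2=w^2$ [DW1, BW].

If $k\ge3$, give three variables weight $2$ and the others weight $3$. Proposition 2.4, with (M1) and heavy loops, shows that $W$ is large.

Let $k=2$. By Propositions 4.1 and 4.4, it suffices to show that $W$ is large or becomes prepared after an automorphism. Cubic potentials in two variables are the same as commutative binary cubics.

If the cubic part vanishes, then $W$ is large by (M2). If it is not a cube, it is linearly equivalent to
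$$(x+y)^3-x^3-y^3\qquad\text{or}\qquad(y+x)^3+(y-x)^3-2y^3.$$
In either case, a linear change makes $W$ prepared of type $D_4$.

We are left with $W=x^3+O_4$. For $m\ge4$ and $\xi$ of degree $m-2$, the substitution $x\mapsto x+\xi$ changes $W$ by $3\xi x^2+O_{m+1}$. So we can prescribe the coefficients of the cyclic words of degree $m$ that contain $x^2$.

Modulo these words, write the quartic part as
$$\mu_0y^4+4\mu_1xy^3+2\mu_2xyxy,$$
and associate to it the quadratic form $\Phi=\mu_0X^2+2\mu_1XY+\mu_2Y^2$. Under this correspondence, $(y+\lambda x)^4$ gives $(X+\lambda Y)^2$. There are four cases.

*Case 1: $\Phi=0$.* We can arrange $W=x^3+O_5$, which is large by Theorem 3.3(3).

*Case 2: $\Phi$ has rank two.* Diagonalise it as $g(X+\lambda Y)^2+h(X+\lambda'Y)^2$, with $gh\ne0$ and $\lambda\ne\lambda'$. We can then arrange
$$W=x^3+g(y+\lambda x)^4+h(y+\lambda'x)^4+O_5.$$
After a linear change, this is prepared of type $E_6$.

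*Case 3: $\Phi$ is a nonzero multiple of $(X+\lambda Y)^2$.* We can arrange $W=x^3+y^4+O_5$. For $m\ge5$ and $\eta$ of degree $m-3$, the substitution $y\mapsto y+\eta$ changes $W$ by $4\eta y^3+O_{m+1}$. So we can also prescribe the words of degree $m$ that contain $y^3$. Removing both kinds of words in successive degrees gives
$$W=x^3+y^4+c_0\,xyxy^2+c_1(xy^2)^2+c_2(xy)^3+O_7,$$
where each word in $O_7$ is a product of factors $xy$ and $xy^2$. Each such word has at least three letters $x$ and at least four letters $y$.

- If $c_0\ne0$, we can make the quintic part $\frac{c_0}5(x+y)^5$. Then $W$ is prepared of type $E_7$.
- If $c_0=0$ and $c_1c_2\ne0$, solve $3h\lambda^2=c_1$ and $2h\lambda^3=c_2$. We can make the sextic part $h(\lambda x+y)^6$. After rescaling $x$, the potential is prepared of type $E_8$.
- If $c_0=c_2=0$, then $W$ is large by Theorem 3.3(1).
- If $c_0=c_1=0$, then $W$ is large by Theorem 3.3(2), with $x$ and $y$ interchanged.

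*Case 4: $\Phi$ is a nonzero multiple of $Y^2$.* We can arrange $W=x^3+h\,xyxy+O_5$ with $h\ne0$. Give $x,y$ weights $2,1$. The only possible term of weight less than $6$ is $gy^5$. If $g=0$, then $W$ is large by (M3).

Suppose that $g\ne0$. Up to rotation,
$$\operatorname{tr}\begin{pmatrix}y&x\\1&0\end{pmatrix}^6=2x^3+6x^2y^2+3xyxy+6xy^4+y^6.$$
The substitution $x\mapsto\frac{2h}3(x+y^2)$ puts the coefficients of $x^3$, $x^2y^2$ and $xyxy$ in the ratio $2:6:3$. A substitution $y\mapsto y+\lambda x+\lambda'y^2$ then changes the weight $6$ part by $5g(\lambda xy^4+\lambda'y^6)$, which adjusts the other two coefficients. The result is prepared of type $E_8'$. ∎

**Corollary 4.6.** Every finite-dimensional $\operatorname{Jac}(W)$ is the contraction algebra of a smooth threefold flop. In particular, it is a symmetric Frobenius algebra.

*Proof.* Finite dimension characterises flopping contractions [DW2], and their contraction algebras are symmetric [Au]. ∎

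## 5 Uniqueness of the separable deformation

In this section, we answer the second question. Hua and Toda [HT] recover Gopakumar–Vafa invariants by counting cyclic modules over the contraction algebra. We show that a virtual count of these modules is preserved by every flat deformation of the algebra, whether or not it comes from a potential.

**Theorem 5.1.** Let $A=\operatorname{Jac}(W)$ be finite-dimensional. Let $\Lambda$ be an algebra over $\mathcal O=\mathbb C[[t]]$, free of finite rank, with $\Lambda/t\Lambda\cong A$. Suppose that
$$\Lambda\otimes_{\mathcal O}K\cong\prod_jM_j(K)^{n_j},\qquad K=\overline{\mathbb C((t))}.$$
Then the numbers $n_j$ depend only on $A$.

*Proof.* Lift the generators to obtain a surjection $\mathcal O\langle x_1,\dots,x_k\rangle\to\Lambda$, with kernel $\mathfrak a$. Put $\Lambda^e=\Lambda\otimes_{\mathcal O}\Lambda^{\mathrm{op}}$. The standard exact sequence
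$$0\to\mathfrak a/\mathfrak a^2\to(\Lambda^e)^k\to\Lambda^e\to\Lambda\to0$$
shows that $\mathfrak a/\mathfrak a^2$ is free over $\mathcal O$ and reduces to the corresponding bimodule for $A$. That bimodule is generated by the $\partial_{x_i}W$, which satisfy (2.1). By Nakayama's lemma and flatness, both the generators and this relation lift. We obtain a complex
$$\Lambda^e\to(\Lambda^e)^k\twoheadrightarrow\mathfrak a/\mathfrak a^2.\tag{5.1}$$

Let $\mathcal H_d$ be the scheme over $\mathcal O$ of rank $d$ modules over the free algebra, equipped with a cyclic vector. It is smooth of relative dimension $(k-1)d^2+d$. If $\mathcal V$ is the tautological bundle, its relative tangent bundle has class $(k-1)\operatorname{End}\mathcal V+\mathcal V$ in $K$-theory.

Let $\mathcal Z_d\subset\mathcal H_d$ be the locus where $\mathfrak a$ acts as zero, with ideal sheaf $\mathcal I$. It is closed in a Grassmannian of $\Lambda$, hence projective over $\mathcal O$. The matrix entries of $\mathfrak a$ generate $\mathcal I$. Tensoring (5.1) with $\operatorname{End}\mathcal V$ over $\Lambda^e$ and taking traces therefore gives a complex on $\mathcal Z_d$,
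$$\operatorname{End}\mathcal V\to(\operatorname{End}\mathcal V)^k\twoheadrightarrow\mathcal I/\mathcal I^2.$$

Adjoin evaluation at the cyclic vector to the first map, obtaining
$$\operatorname{End}\mathcal V\to(\operatorname{End}\mathcal V)^k\oplus\mathcal V.$$
At a point over $t=0$, its kernel consists of the endomorphisms that commute with all $x_i$ and kill the cyclic vector. This kernel is zero. By properness, the map is a subbundle inclusion on all of $\mathcal Z_d$.

Its cokernel $\mathcal E$ has rank $(k-1)d^2+d$. It surjects onto $\mathcal I/\mathcal I^2$, by the map that is zero on $\mathcal V$. Thus $[\mathcal E\to\Omega_{\mathcal H_d/\mathcal O}|_{\mathcal Z_d}]$ is a relative perfect obstruction theory of virtual dimension zero. The degree $N_d$ of its virtual class is the same on the special and geometric generic fibres [BF]. On the special fibre, the construction depends only on $W$.

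Each component $Z$ of the geometric generic fibre is a product of Grassmannians $\operatorname{Gr}(i,j)$, one for each factor $M_j(K)$, with $\sum ij=d$. If $\mathcal Q$ runs over their tautological quotient bundles, then in $K$-theory
$$\mathcal V=\sum j\mathcal Q,\qquad T_Z=\mathcal V-\sum\operatorname{End}\mathcal Q.$$
The obstruction bundle therefore has class
$$T_Z-T_{\mathcal H_d}+\mathcal E^*=T_Z-\mathcal V+\mathcal V^*=T_Z^*.$$
Its top Chern number is $\prod(-1)^{i(j-i)}\binom ji$. Summing over all components gives
$$\sum_{d\ge0}N_dq^d=\prod_j\big(1-(-q)^j\big)^{jn_j}.$$
The left side does not depend on $\Lambda$, and it determines $n_1,n_2,\dots$ successively. ∎

For the contraction algebra of a flop, a geometric deformation has the Gopakumar–Vafa invariants as its multiplicities [To, HT]. By Theorem 5.1, so does every semisimple deformation. This proves Wemyss's conjecture in all types.
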